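\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\bv}{\mathbf}
\newcommand{\mat}[4]{\left(\begin{matrix} #1 & #2 \\ #3 & #4 \end{matrix}\right)}
\newcommand{\be}{\begin{equation*}}
\newcommand{\ee}{\end{equation*}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diag}{diag}

\title{Parabolic Words and Badly Approximable Multiples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the continued fractions of the integer multiples of a real number. We construct an infinite sequence of pairwise coprime integers, and uncountably many real numbers $x$, such that the multiples of $x$ by all products of distinct terms of the sequence have partial quotients bounded by one constant. There can be $(\log Q)^{1-\eps}$ such multipliers up to $Q$. This disproves the conjecture of Harrap and Haynes that the mixed Littlewood conjecture holds with two pseudo-absolute values. In fact, the statement fails with any number of pseudo-absolute values.
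\end{abstract}

\maketitle

\section{Introduction}

A {\em pseudo-absolute value sequence} $\mc{D}$ is a sequence of integers $1 = e_0 < e_1 < e_2 < \cdots$ in which each term divides the next. It assigns to an integer $q \geq 1$ the size
\be
|q|_{\mc{D}} = \min \{ 1/e_k : e_k \text{ divides } q \},
\ee
which is the $p$-adic absolute value when $e_k = p^k$ for a prime $p$. Let $\|y\|$ be the distance from $y \in \R$ to the nearest integer. Given sequences $\mc{D}_1,\dots,\mc{D}_r$, a basic question is whether
\begin{equation} \label{eq:mixed}
\inf_{q \geq 1} \; q \, |q|_{\mc{D}_1} \cdots |q|_{\mc{D}_r} \, \|qx\| = 0
\end{equation}
for every $x \in \R$. For $r = 1$, this is the {\em mixed Littlewood conjecture} of de Mathan and Teuli\'e \cite{dMT}, see \cite{Bug} for a survey. Each extra factor makes (\ref{eq:mixed}) easier to satisfy. Harrap and Haynes \cite[Section 1]{HH} proposed the weaker conjecture that (\ref{eq:mixed}) holds for $r = 2$ and every pair $\mc{D}_1,\mc{D}_2$.

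For one sequence of the form $(p^k)$, the exceptions to (\ref{eq:mixed}) have Hausdorff dimension zero \cite{EK}. For an arbitrary sequence, there is no exception whose continued fraction has a recurrent tail \cite{BBEK}. For two sequences, there are cases in which (\ref{eq:mixed}) is known for all $x$. Einsiedler and Kleinbock \cite{EK} deduced it from Furstenberg's theorem \cite{Fur} when $\mc{D}_1 = (a^k)$ and $\mc{D}_2 = (b^k)$ with $a,b$ multiplicatively independent. Harrap and Haynes proved it when $\mc{D}_1 = (a^k)$ and $\mc{D}_2 = (e_k)$ involves finitely many primes, none dividing $a$, and satisfies $\log e_k \leq k^{\delta}$ for some $\delta$ and all $k \geq 2$.

In the other direction, Badziahin and Velani \cite{BV} showed that for $r = 1$ the infimum can be positive after inserting a factor $\log q \log\log q$. When $e_k/e_{k-1} = 2^{2^k}$, they reduced this factor to $\log\log q \log\log\log q$, and they suggested that counterexamples may be easier to find among rapidly growing sequences. Counterexamples to the function field analogue with one place are known in odd characteristic \cite{ANL}, \cite{LS}.

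A failure of (\ref{eq:mixed}) requires many multiples of $x$ to be badly approximable with the same constant. We show that this can happen for a multiplicative cube of infinite dimension.

\begin{thm} \label{thm:cube}
For every $\eps > 0$, there are a constant $c > 0$, pairwise coprime integers $d_1,d_2,\ldots > 1$ with $\log d_k = O((2+\eps)^k)$, and uncountably many $x \in \R$ such that
\be
q \, \|qnx\| \geq c
\ee
for all $q \geq 1$ and all products $n$ of finitely many distinct $d_k$.
\end{thm}

In particular, the partial quotients of all of the numbers $nx$ are at most $1/c$. There are $2^k$ products of $d_1,\dots,d_k$, and their logarithms are $O((2+\eps)^k)$. Thus, for any $\theta < 1$, we can arrange that the number of multipliers $n \leq Q$ is at least $(\log Q)^\theta$ for all large $Q$. For comparison, a counterexample to the $p$-adic Littlewood conjecture would have on the order of $\log Q$ multipliers. Theorem \ref{thm:cube} also shows that the Lagrange constant $\liminf_q q\|qnx\|$ need not tend to $0$ as $n \to \infty$, which answers \cite[Problem 3.2]{BBEK}. Its infimum over all $n$ is always $0$, by \cite{EFS}.

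Partition the $d_k$ into infinitely many infinite sets, and take the partial products within each set. This gives sequences $\mc{D}_1,\mc{D}_2,\ldots$ and numbers $x$ for which the infimum in (\ref{eq:mixed}) is at least $c$ for every $r$. When $r$ is fixed, the sequences can grow more slowly.

\begin{thm} \label{thm:sequences}
For every $r \geq 1$ and $\eps > 0$, there are pseudo-absolute value sequences $\mc{D}_1,\dots,\mc{D}_r$, each satisfying $\log e_k = O((1+\eps)^k)$, and uncountably many $x \in \R$ such that
\be
\inf_{q \geq 1} \; q \, |q|_{\mc{D}_1} \cdots |q|_{\mc{D}_r} \, \|qx\| > 0 .
\ee
\end{thm}

The case $r = 2$ disproves the conjecture of Harrap and Haynes, and with it the stronger conjecture for $r = 1$. Our sequences have unbounded ratios and involve infinitely many primes, so they leave the $p$-adic Littlewood conjecture open.

Our use of parabolic words is suggested by Winsor's construction \cite{Win} of infinite families of periodic $\lambda$-continued fractions for the Hecke group $G_{18}$. He inserts blocks on both sides of a fixed core, propagates finitely many matrix identities by a recurrence, and uses reduced words to keep track of the result. The two periods $(2,2,-2,-2)$ and $(4,1,-4,-1)$ behind his first family give matrices that are conjugate by $\diag(2,1)$, even when $\lambda$ is an indeterminate. So an identity between words can force a continued fraction and one of its multiples to be bounded together. Our identities have a similar effect, with polynomial multipliers. For example, in the usual notation for continued fractions,
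\begin{equation} \label{eq:example}
(1+\lambda)^2 \, [1; -\lambda, \tfrac12, \tfrac43 \lambda, \tfrac32] = \lambda + \lambda^2 + [-3; -\tfrac16 \lambda, 6] .
\end{equation}
Our recurrence replaces $\lambda$ by a polynomial and surrounds each parabolic factor of a word by a block and its inverse. Iterating identities like (\ref{eq:example}) alone creates new coefficients at every step. The main new ingredient is Theorem \ref{thm:reset}, which returns any finite alphabet to a fixed alphabet of four letters.

Two-sided insertion goes back to the folding lemma, and specializing polynomial continued fractions at an integer is a standard way to use it, see \cite{vdPS} and \cite{Coh}. Related constructions in real quadratic fields appear in \cite{McM} and \cite{Mer}. We also use a classical expansion of Stieltjes \cite{Sti}, and the commutation rule (\ref{eq:darboux}) below is a discrete Darboux transformation. Our constants are effective but very large.

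We end the introduction with two questions that our construction does not reach.

\begin{ques}
Can $x$ have uniformly badly approximable multiples $nx$ for at least $\log Q$ integers $n \leq Q$, for all large $Q$? Can (\ref{eq:mixed}) fail for sequences that involve only finitely many primes?
\end{ques}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Substitutions of parabolic words}

Throughout this section, $\lambda$ is an indeterminate. We first describe how polynomial matrices act on words in parabolic elements. We then construct one kind of substitution that realizes multiplication, and another that shrinks the alphabet. \\

\paragraph{\bf Words and continued fractions.} For a column vector $\bv{a}$ and a scalar $t$, let $P_{\bv{a}}(t)$ be the matrix of determinant $1$ given by
\be
P_{\bv{a}}(t) \, \bv{b} = \bv{b} + t \det(\bv{b},\bv{a}) \, \bv{a} .
\ee
Then $P_{\bv{a}}(t)P_{\bv{a}}(t') = P_{\bv{a}}(t+t')$ and $P_{c\bv{a}}(t) = P_{\bv{a}}(c^2 t)$. For any matrix $A$ with $\det A \neq 0$,
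\begin{equation} \label{eq:conj}
A \, P_{\bv{a}}(t \det A) \, A^{-1} = P_{A\bv{a}}(t) .
\end{equation}
For $v \in \Q$, we write $\bv{v}$ for the column vector $(v,1)$, and we abbreviate $P_{\bv{v}}$ to $P_v$. A dot denotes the action of a matrix by M\"obius transformations, and we write
\be
[a_0;a_1,\dots,a_n] = a_0 + \cfrac{1}{a_1 + \cfrac{1}{\ddots + \cfrac{1}{a_n}}} .
\ee
Since $P_v(t) \cdot y = [v; t, y - v]$, we have
\begin{equation} \label{eq:cf}
P_{v_1}(t_1) \cdots P_{v_r}(t_r) \cdot v_{r+1} = [v_1; t_1, v_2 - v_1, t_2, \dots, t_r, v_{r+1} - v_r] .
\end{equation}

A {\em word} of length $r$ is a product
\be
P_{v_1}(m_1 \lambda) \cdots P_{v_r}(m_r \lambda)
\ee
with {\em letters} $v_i \in \Q$ and {\em exponents} $m_i \in \Q$. It is {\em reduced} if no exponent is zero and consecutive letters are distinct. Any word can be reduced without changing its value or introducing new letters. For finite sets $V \subset \Q$ and $M \subset \Q \setminus \{0\}$, let $\mc{F}(V,M)$ be the set of vectors that have an {\em expansion}
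\begin{equation} \label{eq:expansion}
\bv{f}(\lambda) = P_{v_1}(m_1 \lambda) \cdots P_{v_r}(m_r \lambda) \, \bv{v}_{r+1}
\end{equation}
with all $v_i \in V$, all $m_i \in M$, and $v_i \neq v_{i+1}$ for $1 \leq i \leq r$. We call $r$ the length of the expansion.

We include a proof of the following classical fact \cite{Sti}.

\begin{lem} \label{lem:stieltjes}
Suppose $f \in \Q(\lambda)$ has the form
\be
f = c_0 + \sum_{j=1}^n \frac{\rho_j}{\lambda + \theta_j}
\ee
with real numbers $\rho_j > 0$ and distinct real numbers $\theta_j > 0$. Then $f = [c_0; m_1\lambda, c_1, \dots, m_n\lambda, c_n]$ for some positive rational numbers $m_1,c_1,\dots,m_n,c_n$.
\end{lem}

\begin{proof}
We may assume $n \geq 1$. The function $F = f - c_0$ is decreasing between its poles, so it has $n-1$ simple zeros, all negative. Thus $1/F = m_1 \lambda + g$, where $m_1 = 1/\sum \rho_j$ and $g$ is a constant $g(\infty)$ plus $n-1$ simple poles on the negative axis with negative residues. We have $g(\infty) \geq g(0) = 1/F(0) > 0$. To the right of each pole, $g$ increases from $-\infty$ and becomes positive before reaching the next pole or $0$. So $g$ has $n-1$ negative zeros, and its derivative is positive at each of them. Hence $1/g \in \Q(\lambda)$ has the same form as $f$, with $n-1$ poles and a positive constant term. The lemma follows by induction.
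\end{proof}

\paragraph{\bf Substitutions.} Let $A$ be a $2 \times 2$ matrix over $\Q[\lambda]$ with $\det A \neq 0$. For $\bv{f} \in \Q[\lambda]^2$, define
\be
(A^\ast \bv{f})(\lambda) = A(\lambda) \, \bv{f}(\lambda \det A(\lambda)) .
\ee
Let $V,V' \subset \Q$ be finite. We call $A$ a {\em substitution from $V$ to $V'$} if for each $v \in V$ there are $v' \in V'$ and a reduced word $g_v$ with letters in $V'$ such that $A\bv{v} = g_v \bv{v}'$, and the following conditions hold.
\begin{enumerate}
\item The word $g_v$ does not end with the letter $v'$.
\item For $v \neq w$, the matrix $g_v^{-1} g_w$ is equal to a nonempty reduced word with letters in $V'$ that does not begin with $v'$ and does not end with $w'$.
\end{enumerate}

\begin{lem} \label{lem:substitution}
Let $A$ be a substitution from $V$ to $V'$. There is a finite set $M_A \subset \Q \setminus \{0\}$ such that for every $M$, the operator $A^\ast$ maps $\mc{F}(V,M)$ into $\mc{F}(V',M \cup M_A)$. An expansion of length $r$ gives an expansion of length at least $2r$.
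\end{lem}

\begin{proof}
By (\ref{eq:conj}), for $v \in V$ and $m \in \Q$,
\be
A \, P_v(m \lambda \det A) \, A^{-1} = P_{A\bv{v}}(m\lambda) = g_v \, P_{v'}(m\lambda) \, g_v^{-1} .
\ee
So for $\bv{f}$ as in (\ref{eq:expansion}),
\be
A^\ast \bv{f} = g_{v_1} \, P_{v_1'}(m_1\lambda) \, \big( g_{v_1}^{-1} g_{v_2} \big) \, P_{v_2'}(m_2 \lambda) \cdots P_{v_r'}(m_r \lambda) \, \big( g_{v_r}^{-1} g_{v_{r+1}} \big) \, \bv{v}_{r+1}' .
\ee
Replace each of the $r$ products in parentheses by the reduced word in condition (2). By conditions (1) and (2), consecutive letters of the resulting expansion are distinct. Let $M_A$ be the set of exponents of the finitely many words $g_v$ and of the reduced words in condition (2).
\end{proof}

The point of Lemma \ref{lem:substitution} is that old exponents are copied without change, so the set of exponents stays finite under iteration. From now on, we fix
\be
V = \{3, 9, 15, 19\} .
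\ee

\paragraph{\bf Multiplying by a polynomial.} Fix an integer $\ell \geq 1$. Let
\be
h_j = 1 + j\lambda \quad (1 \leq j \leq 2\ell), \qquad \Delta = h_1 \cdots h_{2\ell} .
\ee
For $J \subset \{1,\dots,\ell\}$, let $h_J = \prod_{j \in J} h_j$ and $c_{J,j} = h_J(-1/j)^2$. Note that $c_{J,j} = 0$ for $j \in J$, and $c_{J,j} > 0$ for $j \notin J$. For an integer $s \geq 1$, let $\Phi_J^{\pm}$ be the upper triangular matrix over $\Q[\lambda]$ with diagonal entries $h_J$ and $\Delta/h_J$ that acts by
\begin{equation} \label{eq:Phi}
\Phi_J^{\pm} \cdot y = \frac{h_J^2}{\Delta} \, y \pm s \sum_{j=1}^{2\ell} \frac{c_{J,j} \lambda}{h_j} .
\end{equation}
Then $\det \Phi_J^\pm = \Delta$ and $\Phi_J^\pm(0) = \Id$. Since $h_j$ divides $h_J^2 - c_{J,j}$, there is $p_J \in \Q[\lambda]$ such that
\begin{equation} \label{eq:multiply}
h_J^2 \, \big( \Phi_{\emptyset}^{\pm} \cdot y \big) = \Phi_J^{\pm} \cdot y \pm \lambda \, p_J(\lambda) .
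\end{equation}

\begin{lem} \label{lem:multiply}
If $s$ is sufficiently large, then each $\Phi_J^\pm$ is a substitution from $V$ to a set of at most $8\ell + 4$ letters, and the associated words $g_v$ are nonempty.
\end{lem}

\begin{proof}
Write $\Phi = \Phi_J^\pm$ and $n = 2\ell - |J| \geq 1$. Since $\deg h_J \leq \deg(\Delta/h_J)$, there are $b_{J,j} \in \Q$ such that $h_J^2/\Delta = 1 + \sum_{j \notin J} b_{J,j} \lambda / h_j$. Thus, for $v \in V$,
\be
\Phi \cdot v = v + \sum_{j \notin J} (b_{J,j} v \pm s c_{J,j}) \left( \frac{1}{j} - \frac{1/j^2}{\lambda + 1/j} \right) .
\ee
Choose $s$ so that $s c_{J,j} > |b_{J,j} v|$ for all $J$, all $j \notin J$ and all $v \in V$. Then the $n$ residues of $\Phi \cdot v$ are nonzero and have the same sign. Lemma \ref{lem:stieltjes} applies to $\Phi \cdot v$ or to its negative. By (\ref{eq:cf}), we get $\Phi \cdot v = g_v \cdot v_{n+1}$ for a reduced word $g_v$ of length $n$ whose last letter is not $v_{n+1}$. Setting $\lambda = 0$ shows that $v_{n+1} = v$. The vectors $\Phi \bv{v}$ and $g_v \bv{v}$ both have coprime coordinates in $\Q[\lambda]$. They are proportional and agree at $\lambda = 0$, so they are equal. This gives condition (1) with $v' = v$.

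Suppose $v \neq w$. If $g_v = g_w$, then $\Phi$ and $g_v$ agree on the independent vectors $\bv{v},\bv{w}$, which is impossible since $\Delta \neq 1$. So $g_v$ and $g_w$ are different reduced words of the same length. In $g_v^{-1} g_w$, cancel their common initial factors. If the first factors that differ have the same letter, combine them into one factor, whose exponent is nonzero. The result is a nonempty reduced word that begins with the last letter of $g_v$ and ends with the last letter of $g_w$. This gives condition (2). The four words $g_v$ have at most $8\ell$ letters in total.
\end{proof}

We fix such an $s$ for each $\ell$. \\

\paragraph{\bf Shrinking the alphabet.} Let
\be
X(t) = \mat{1}{t}{0}{1} = P_{(1,0)}(-t), \quad Y(t) = \mat{1}{0}{t}{1} = P_{(0,1)}(t) .
\ee
An {\em elementary product} is a product of factors $X(m\lambda)$ and $Y(m\lambda)$ with $m \in \Q$. We first show that elementary products can be interpolated.

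\begin{lem} \label{lem:interpolate}
Let $t_1 < \cdots < t_n$ be positive rational numbers. There is an elementary product $g$ with at most $8n+6$ factors such that $g(t_i) = X(1)$ for $1 \leq i \leq n$.
\end{lem}

\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be positive rational numbers. Let $a \in \Q[z]$ be the polynomial of degree at most $n$ with $a(0) = 1$ and $a(t_i^2) = (-1)^i \alpha_i$, and let $b(z) = \prod_i (t_i^2 - z)$. By the sign changes of $a$, we have $a(z) = \prod_i (1 - z/\theta_i)$ with
\be
0 < \theta_1 < t_1^2 < \theta_2 < t_2^2 < \cdots < \theta_n < t_n^2 .
\ee
This interlacing shows that $b(-\lambda)/a(-\lambda)$ has positive residues at its poles $-\theta_i$. Apply Lemma \ref{lem:stieltjes} to this function, replace $\lambda$ by $-\lambda^2$, and multiply by $\lambda$. We obtain
\be
\frac{\lambda \, b(\lambda^2)}{a(\lambda^2)} = [c_0\lambda; -m_1\lambda, c_1\lambda, \dots, -m_n \lambda, c_n \lambda]
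\ee
with rational $c_i, m_i$. Therefore the first column of
\be
g_\alpha = Y(c_0\lambda) X(-m_1\lambda) Y(c_1\lambda) \cdots X(-m_n\lambda) Y(c_n\lambda)
\ee
is proportional to $(a(\lambda^2), \lambda b(\lambda^2))$. Both vectors have coprime coordinates and equal $(1,0)$ at $\lambda = 0$, so they are equal. In particular, the first column of $g_\alpha(t_i)$ is $(\pm\alpha_i, 0)$. By (\ref{eq:conj}), the value of $g_\alpha X(\lambda) g_\alpha^{-1}$ at $t_i$ is $X(\alpha_i^2 t_i)$.

Every positive rational number is a difference of two nonzero rational squares. Choose positive $\alpha_i, \beta_i \in \Q$ with $\alpha_i^2 - \beta_i^2 = 1/t_i$, and let $g = g_\alpha X(\lambda) g_\alpha^{-1} g_\beta X(-\lambda) g_\beta^{-1}$.
\end{proof}

For nonzero $u,z \in \Q$, define
\be
L_u(z) = \mat{uz\lambda}{1}{-1}{u\lambda/z} .
\ee
Multiplying out both sides shows that for $m \in \Q$,
\begin{equation} \label{eq:darboux}
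\begin{aligned}
L_u(z) \, Y(m\lambda) &= Y\big(m\lambda/(zz')\big) \, L_u(z'), && \text{where } z' = X(m/u) \cdot z, \\
L_u(z) \, X(-m\lambda) &= X(-mzz'\lambda) \, L_u(z'), && \text{where } z' = Y(m/u) \cdot z,
\end{aligned}
\end{equation}
provided that $z' \notin \{0,\infty\}$.

\begin{lem} \label{lem:darboux}
Let $u_1,\dots,u_n$ be distinct positive rational numbers. There are an elementary product $W$ with at most $8n+8$ factors and elementary products $W_1,\dots,W_n$ such that
\be
L_{u_i}(1) \, W = W_i \, L_{u_i}(2), \quad 1 \leq i \leq n .
\ee
\end{lem}

\begin{proof}
By Lemma \ref{lem:interpolate}, there is an elementary product $g = g_k \cdots g_1$ with $k \leq 8n+6$ factors whose value at each $1/u_i$ is $X(1)$. For $a \in \Q$, let $g_0 = X(a\lambda)$ and $g_{k+1} = X(-a\lambda)$, and define
\be
z_{i,j} = (g_j \cdots g_1 g_0)(1/u_i) \cdot 1, \quad 0 \leq j \leq k+1 .
\ee
Translations commute, so $z_{i,k+1} = 2$. For $j \leq k$, the point $z_{i,j}$ is the image of $1 + a/u_i$ under a M\"obius transformation that does not depend on $a$. We can therefore choose $a$ so that no $z_{i,j}$ is $0$ or $\infty$.

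Let $\tilde{g}_j = Y(m\lambda)$ if $g_j = X(m\lambda)$, and let $\tilde{g}_j = X(-m\lambda)$ if $g_j = Y(m\lambda)$. Let $W = \tilde{g}_0 \tilde{g}_1 \cdots \tilde{g}_{k+1}$. Using (\ref{eq:darboux}), move $L_{u_i}(1)$ to the right past the factors of $W$, one at a time. Its argument runs through $z_{i,0},\dots,z_{i,k+1} = 2$, and an elementary product $W_i$ is left behind.
\end{proof}

\begin{thm} \label{thm:reset}
For every nonempty finite set $U \subset \Q$, there is a substitution from $U$ to $V$ of the form
\be
R = \mat{6\lambda}{\beta(\lambda)}{0}{\delta(\lambda)}
\ee
with $\beta(0) = 9$, $\delta(0) = 1$, and $\deg \delta \leq 16|U| + 16$.
\end{thm}

\begin{proof}
Choose $p \in \Q$ so that $y + p > 0$ for all $y \in U$, and apply Lemma \ref{lem:darboux} to the numbers $u = y + p$. Denote the resulting products by $W$ and $W_y$. Let
\be
K = \mat{0}{1}{-1}{0}, \quad C = \frac{1}{2} \mat{15}{-3}{1}{-1} ,
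\ee
so that $L_u(1) = u\lambda \Id + K$. The matrix $C$ sends
\begin{gather*}
(1,1) \mapsto (6,0), \quad (1,-1) \mapsto (9,1), \quad (2,\tfrac12) \mapsto \tfrac34 (19,1), \\
(1,0) \mapsto \tfrac12 (15,1), \quad (0,1) \mapsto -\tfrac12 (3,1) .
\end{gather*}
Define $R$ by requiring that for all $y \in \Q$,
\be
R \bv{y} = C \, W^{-1} L_{y+p}(1) \, W \binom{1}{1} = (y+p)\lambda \binom{6}{0} + C \, W^{-1} K W \binom{1}{1} .
\ee
The right-hand side is an affine function of $y$, so this defines a matrix. Its first column is $(6\lambda,0)$. Since $W(0) = \Id$, its second column is $(9,1)$ at $\lambda = 0$. The degree of $\delta$ is at most twice the number of factors of $W$.

Now let $y \in U$ and $u = y + p$. We have
\be
C L_u(2) \binom{1}{1} = \binom{9}{1} + \frac{3u\lambda}{4} \binom{19}{1} = P_{19}\Big(-\frac{3u}{40}\lambda\Big) \binom{9}{1} ,
\ee
so Lemma \ref{lem:darboux} gives
\be
R\bv{y} = \big( C W^{-1} W_y C^{-1} \big) \, P_{19}\Big(-\frac{3u}{40}\lambda\Big) \binom{9}{1} .
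\ee
By (\ref{eq:conj}), conjugation by $C$ turns an elementary product into a word with letters $15$ and $3$. Thus $R\bv{y} = g_y \bv{y}'$, where $y' = 9$ and $g_y$ is a reduced word with letters in $\{3,15,19\}$. For distinct $y,w \in U$, we have $R\bv{y} \neq R\bv{w}$, so $g_y^{-1} g_w$ reduces to a nonempty word. The letter $9$ does not occur in any of these words, so conditions (1) and (2) hold.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Continued fraction expansions of multiples}

We now alternate the two kinds of substitution and specialize $\lambda$ to an integer. Both theorems in the introduction follow from one statement, Theorem \ref{thm:general} below. \\

\paragraph{\bf Partial quotients with signs.} The continued fractions that we obtain have partial quotients of both signs, so we record the usual estimate in this setting.

\begin{lem} \label{lem:bad}
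Let $y = [a_0;a_1,\dots,a_n]$, where the $a_i$ are integers and $3 \leq |a_i| \leq B$ for $1 \leq i \leq n$. Then $|y - a_0| \leq 1/2$, and
\be
q \, \|qy\| \geq \frac{1}{4(B+1)} \quad \text{ for } 1 \leq q \leq 2^{n-1} .
\ee
\end{lem}

\begin{proof}
By descending induction, the complete quotients $y_i = [a_i;\dots,a_n]$ satisfy $|y_i| \geq 2$ for $i \geq 1$. This gives the first claim. Let $p_i/q_i$ be the convergents, with $q_{-1} = 0$, $q_0 = 1$ and $q_i = a_i q_{i-1} + q_{i-2}$. By induction,
\be
2|q_{i-1}| \leq |q_i| \leq (B+1)|q_{i-1}|, \quad 1 \leq i \leq n .
\ee
For $i < n$ we have $|q_i y - p_i| = 1/|y_{i+1} q_i + q_{i-1}| \leq 1/|q_i|$, and $q_n y - p_n = 0$.

Given $q \leq 2^{n-1}$, let $i$ be the least index with $|q_i| \geq 2q$. Then $i \geq 1$ and $|q_i| < 2(B+1)q$. Since $p_i/q_i$ is in lowest terms, it is different from $p/q$ for every $p \in \Z$. Hence
\be
1 \leq |pq_i - qp_i| \leq |q_i| \, |qy - p| + q \, |q_i y - p_i| \leq 2(B+1) \, q \, |qy - p| + \tfrac12 . \qedhere
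\ee
\end{proof}

\paragraph{\bf A tower of integers.} Fix $\ell \geq 1$ and a collection $\mc{J}$ of subsets of $\{1,\dots,\ell\}$ that contains the empty set. By Lemma \ref{lem:multiply}, there is a set $U$ with $|U| \leq 16\ell|\mc{J}| + 4$ such that $\Phi_J^+$ and $\Phi_J^-$ are substitutions from $V$ to $U$ for every $J \in \mc{J}$. Let $R$ be the substitution from $U$ to $V$ given by Theorem \ref{thm:reset}. Let $M$ be the union of the sets $M_A$ of Lemma \ref{lem:substitution} for these finitely many substitutions. Then each of the operators
\begin{equation} \label{eq:operators}
R^\ast \circ (\Phi_J^\pm)^\ast, \quad J \in \mc{J},
\end{equation}
maps $\mc{F}(V,M)$ into itself.

Let $D \geq 1$ be a common denominator for the elements of $M$, for the coefficients of the entries of $R$ and $\Phi_J^\pm$, and for the coefficients of the polynomials $p_J$. Define
\begin{equation} \label{eq:tower}
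\lambda_0 = 6 \, \ell! \, D, \qquad \mu_k = 6 \lambda_k^2 \, \delta(\lambda_k), \qquad \lambda_{k+1} = \mu_k \, \Delta(\mu_k) .
\end{equation}
At any multiple of $\lambda_0$, the matrices $R$ and $\Phi_J^\pm$ have integer entries, and the values of $\delta$ and $\Delta$ are congruent to $1$ modulo $6$. By induction, $\lambda_k$ and $\mu_k$ are nonzero multiples of $\lambda_0$, and $|\mu_k| \geq 6\lambda_k^2 \geq 216$. Our multipliers are built from the integers
\be
d_{k,j} = (1 + j\mu_k)^2 > 1, \quad k \geq 0, \; 1 \leq j \leq \ell .
\ee

These integers are pairwise coprime. Indeed, for $i \neq j$, a prime dividing both $1 + i\mu_k$ and $1 + j\mu_k$ would divide $i - j$ and hence $\mu_k$, which is impossible. For $k' > k$, the integer $1 + j\mu_k$ divides $\lambda_{k+1}$ and hence $\mu_{k'}$, so it is coprime to $1 + i\mu_{k'}$.

Let $\sigma = (\sigma_k)_{k \geq 0}$ be a sequence of signs, and let $\bv{J} = (J_k)_{k \geq 0}$ be a sequence in $\mc{J}$. The integer matrices
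\be
A_k = R(\lambda_k) \, \Phi_{J_k}^{\sigma_k}(\mu_k)
\ee
are upper triangular, and $\det A_k = \lambda_{k+1}/\lambda_k$. Define the rational numbers
\be
x_n(\sigma,\bv{J}) = A_0 A_1 \cdots A_{n-1} \cdot 3 .
\ee

\begin{lem} \label{lem:uniform}
There is $c > 0$, independent of $n$, $\sigma$ and $\bv{J}$, such that
\be
q \, \| q \, x_n(\sigma,\bv{J}) \| \geq c \quad \text{ for } n \geq 1 \text{ and } 1 \leq q \leq 2^{n} .
\ee
Moreover, $A_k \cdots A_{n-1} \cdot 3 \in [2,20]$ for all $k \leq n$.
\end{lem}

\begin{proof}
By (\ref{eq:tower}), if $\bv{f} = R^\ast (\Phi_{J_k}^{\sigma_k})^\ast \bv{g}$, then $\bv{f}(\lambda_k) = A_k \, \bv{g}(\lambda_{k+1})$. Starting with the constant vector $(3,1)$ and applying $n$ of the operators (\ref{eq:operators}), we find $\bv{f} \in \mc{F}(V,M)$ such that $x_n(\sigma,\bv{J})$ is the ratio of the coordinates of $\bv{f}(\lambda_0)$. The first substitution produces a nonempty word and each later one at least doubles the length, so $\bv{f}$ has an expansion (\ref{eq:expansion}) of length $r \geq n$. By (\ref{eq:cf}),
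\be
x_n(\sigma,\bv{J}) = [v_1; m_1\lambda_0, v_2 - v_1, \dots, m_r\lambda_0, v_{r+1} - v_r] .
\ee
Each $m_i\lambda_0$ is a nonzero multiple of $6$, and $4 \leq |v_{i+1} - v_i| \leq 16$. Lemma \ref{lem:bad} applies with $B = \max(16, \lambda_0 \max_{m \in M} |m|)$ and $2r \geq n+1$ partial quotients, which proves the first claim. The same argument with $\lambda_k$ in place of $\lambda_0$ shows that $A_k \cdots A_{n-1} \cdot 3$ lies within $1/2$ of an element of $V$.
\end{proof}

\begin{lem} \label{lem:congruence}
Suppose $\bv{J}$ and $\bv{J}'$ agree except at one index $k < n$, where $J_k = \emptyset$ and $J_k' = J$. Then
\be
\Big( \prod_{j \in J} d_{k,j} \Big) \, x_n(\sigma,\bv{J}) - x_n(\sigma,\bv{J}') \in \Z .
\ee
\end{lem}

\begin{proof}
Let $h = h_J(\mu_k)$, so that the product above is $h^2$. The integer matrix
\be
A_0 \cdots A_{k-1} R(\lambda_k) = \mat{a}{b}{0}{e}
\ee
is the same for $\bv{J}$ and $\bv{J}'$. Its determinant is $ae = \mu_k/\lambda_0$, so $\mu_k/e = a\lambda_0$. Let $y = \Phi_\emptyset^{\sigma_k}(\mu_k) A_{k+1} \cdots A_{n-1} \cdot 3$. By (\ref{eq:multiply}),
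\be
x_n(\sigma,\bv{J}) = \frac{ay + b}{e}, \qquad x_n(\sigma,\bv{J}') = \frac{a \big( h^2 y - \sigma_k \mu_k \, p_J(\mu_k) \big) + b}{e} .
\ee
Therefore
\be
h^2 x_n(\sigma,\bv{J}) - x_n(\sigma,\bv{J}') = ab\lambda_0 \, \frac{h^2 - 1}{\mu_k} + \sigma_k a^2 \lambda_0 \, p_J(\mu_k) .
\ee
Both terms are integers, since $h \equiv 1$ modulo $\mu_k$ and $\lambda_0 p_J$ has integer coefficients.
\end{proof}

\paragraph{\bf Uniformly badly approximable multiples.} It remains to pass to the limit.

\begin{thm} \label{thm:general}
For uncountably many $x \in \R$, we have $q \, \|qdx\| \geq c$ for all $q \geq 1$ and all integers
\begin{equation} \label{eq:multiplier}
d = \prod_{k \geq 0} \; \prod_{j \in J_k} d_{k,j},
\end{equation}
where $J_k \in \mc{J}$ and $J_k = \emptyset$ for all but finitely many $k$. Moreover, there is an absolute constant $C_0$ such that, with $N = C_0 \, \ell^2 |\mc{J}|$,
\begin{equation} \label{eq:growth}
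\sum_{i=0}^{k} \sum_{j=1}^{\ell} \log d_{i,j} = O(N^k) \quad \text{ as } k \to \infty .
\end{equation}
\end{thm}

\begin{proof}
Fix $\sigma$, and let $x_n(\sigma)$ be the number $x_n(\sigma,\bv{J})$ with $J_k = \emptyset$ for all $k$. In this case, $A_k$ acts as an affine map with slope $6\lambda_k / (\delta(\lambda_k) \Delta(\mu_k))$, which is at most $1/2$ in absolute value. By the second claim of Lemma \ref{lem:uniform}, the limits
\be
y_k(\sigma) = \lim_{n \to \infty} A_k \cdots A_{n-1} \cdot 3
\ee
exist and lie in $[2,20]$. Let $x(\sigma) = y_0(\sigma) = \lim_n x_n(\sigma)$.

Let $d$ be as in (\ref{eq:multiplier}), with associated sequence $\bv{J}$. Applying Lemma \ref{lem:congruence} once for each nonempty $J_k$, we see that $d \, x_n(\sigma) - x_n(\sigma,\bv{J}) \in \Z$ for all large $n$. By Lemma \ref{lem:uniform}, for each $q \geq 1$,
\be
q \, \|q d \, x(\sigma)\| = \lim_{n \to \infty} q \, \| q \, x_n(\sigma,\bv{J}) \| \geq c .
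\ee

Next we show that $x(\sigma)$ determines $\sigma$. For each $k$, the number $x(\sigma)$ is the image of
\be
\Phi_\emptyset^{\sigma_k}(\mu_k) \cdot y_{k+1}(\sigma) = \frac{y_{k+1}(\sigma)}{\Delta(\mu_k)} + \sigma_k s \sum_{j=1}^{2\ell} \frac{\mu_k}{1 + j\mu_k}
\ee
under an injective affine map that depends only on $\sigma_0,\dots,\sigma_{k-1}$. Since $|\mu_k| \geq 216$, the first term has absolute value less than $1/2$, and the sum over $j$ is greater than $1/2$. So this number has sign $\sigma_k$. By induction on $k$, distinct sequences of signs give distinct numbers $x(\sigma)$.

Finally, $\lambda_{k+1}$ is a fixed polynomial in $\lambda_k$ of degree $(2\ell+1)(2 + \deg\delta)$. Since $\deg \delta \leq 16|U| + 16$ and $|U| \leq 20\ell|\mc{J}|$, this degree is at most $N$ for an absolute constant $C_0 \geq 2$. Thus $\log|\lambda_{k+1}| \leq N \log|\lambda_k| + O(1)$, and so $\log|\lambda_k| = O(N^k)$. The product of the $d_{i,j}$ with $i \leq k$ divides $\lambda_{k+1}^2$, which proves (\ref{eq:growth}).
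\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let $\mc{J}$ consist of all subsets of $\{1,\dots,\ell\}$, and let $d_{k\ell + j} = d_{k,j}$. Every product of distinct terms of this sequence has the form (\ref{eq:multiplier}). By (\ref{eq:growth}), we have $\log d_k = O(N^{k/\ell})$ with $N = C_0 \ell^2 2^\ell$. For $\ell$ large enough, $N^{1/\ell} \leq 2 + \eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sequences}]
Let $\ell = rb$ for an integer $b \geq 1$, and divide $\{1,\dots,\ell\}$ into $r$ intervals $I_1,\dots,I_r$ of length $b$. Let $\mc{J}$ consist of the $(b+1)^r$ sets that meet each interval in an initial segment, possibly empty. For $1 \leq i \leq r$, list the integers $d_{k,j}$ with $j \in I_i$ in lexicographic order of $(k,j)$, and let $\mc{D}_i$ be the sequence of partial products.

Given $q \geq 1$, the integers $1/|q|_{\mc{D}_i}$ are pairwise coprime divisors of $q$. Their product $d$ therefore divides $q$, and it has the form (\ref{eq:multiplier}). For $x$ as in Theorem \ref{thm:general},
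\be
q \, |q|_{\mc{D}_1} \cdots |q|_{\mc{D}_r} \, \|qx\| = \frac{q}{d} \, \Big\| \frac{q}{d} \, dx \Big\| \geq c .
\ee
By (\ref{eq:growth}), each $\mc{D}_i$ satisfies $\log e_k = O(N^{k/b})$ with $N = C_0 r^2 b^2 (b+1)^r$. For $b$ large enough, $N^{1/b} \leq 1 + \eps$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
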